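# The Arctic Curve of Alternating Sign Trapezoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the four frozen corners of a large random alternating sign trapezoid of arbitrary aspect ratio. Trapezoids are weighted by the four statistics of Fischer and Höngesberg, with a weight $1\le M<4$ for each $-1$ and arbitrary positive weights for the other three statistics. The arctic curve is given explicitly by elliptic functions, and it is algebraic for the $1$-, $2$- and $3$-enumeration. When a weight on the $10$-columns exceeds $M+\sqrt M$, there is a phase transition and the curve acquires a straight segment. The proof combines a determinant for the six-vertex model with a form of the tangent method that is stable under changes of measure of exponential size.

## 1 Introduction

Alternating sign triangles were introduced by Ayyer, Behrend and Fischer [ABF20], who proved that they are counted by the same numbers as alternating sign matrices. Their generalisation, the alternating sign trapezoids, are equinumerous with column strict shifted plane partitions of a fixed class. Fischer [Fis19] refined this equality by three statistics, and Höngesberg [Hön20] added the number of $-1$s as a fourth. In this paper, we ask what a typical trapezoid looks like under this fourfold weight.

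For alternating sign matrices, the corresponding question has a long history. The nonzero entries of a large random matrix stay inside an *arctic curve*. This curve was predicted by Colomo and Pronko [CP10] and derived again by the tangent method of Colomo and Sportiello [CS16]. Aggarwal [Agg20] proved the prediction for the uniform measure. Liao and Zhang [LZ26] and Mucciconi and Vijay [MV26] have treated weighted matrices, and Bufetov and Obukhov [BO26] have found the limit shape inside the curve in the uniform case.

All these results concern fixed boundary conditions. A trapezoid has two free sides, since the positions of the columns with sum $1$ are random. We are not aware of an earlier prediction for its arctic curve.

We first recall the objects and the statistics.

**Definition 1.1.** Let $n\ge1$ and $l\ge2$. An *$(n,l)$-alternating sign trapezoid* is an array $A=(A_{i,j})$ with $1\le i\le n$ and $i\le j\le 2n+l-1-i$ and with entries in $\{-1,0,1\}$ such that

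- all partial row sums from the left and all partial column sums from the top are $0$ or $1$;
- every row has sum $1$;
- each of the $l-2$ central columns has sum $0$.

An entry is *inner* if it is neither the first nor the last of its row. A column is a *$0$-column* or a *$1$-column* according to its sum. A $1$-column is a *$10$-column* or an *$11$-column* according to its bottom entry. Put

$$
\begin{aligned}
\mu(A)&=\#\,{-1}\text{s},&r(A)&=\#\,1\text{-columns among the first }n,\\
p(A)&=\#\,10\text{-columns among the first }n,&q(A)&=\#\,10\text{-columns among the last }n.
\end{aligned}
$$

For example, $(\mu,r,p,q)=(1,1,1,0)$ for the $(3,3)$-trapezoid

$$
\begin{array}{rrrrrrr}0&0&0&1&0&0&0\\&0&1&-1&0&1&\\&&0&0&1&&\end{array}
$$

Let $\mathbb P$ be the probability measure proportional to $M^{\mu}R^{r}P^{p}Q^{q}$. Throughout, $1\le M<4$ and $R,P,Q>0$ are fixed, and

$$
M=4\cos^2\eta,\qquad 0<\eta\le\pi/3,\qquad n\to\infty,\qquad l/n\to\lambda\in[0,\infty).
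$$

We place the entry $A_{i,j}$ at the point $(x,y)=\frac1n\left(j-n-\frac{l-1}2,\ i\right)$. In the limit, the array fills the trapezoid

$$
\mathcal T=\{0\le y\le1,\ |x|\le 1+\lambda/2-y\}.
$$

The answer involves one special function $\zeta$ on $(0,\eta)$. If $\lambda=0$, then $\zeta(\xi)=\pi/(\eta\sin(\pi\xi/\eta))$. If $\lambda>0$, put

$$
\phi(w)=\frac12\int_0^w\sum_{j\in2\mathbb Z+1}\frac{\sin2\eta\;dt}{\cosh(t-jT)+\cos2\eta},\qquad
z(w)=\frac1{\phi'(0)}\sum_{k\in\mathbb Z}\frac{\pi/T}{\sin(\pi(w-2\pi \mathrm ik)/T)} .
\tag{1.1}
$$

Here $T>0$ is the unique solution of $z(\mathrm i(\pi-2\eta))=-\mathrm i\lambda$; see Lemma 3.2. The function $\phi$ increases from $0$ to $\eta$ on $[0,T]$, and we define $\zeta(\phi(w))=z(w)$. Now set

$$
\begin{aligned}
\omega(\xi)&=\cot(\eta+\xi)+\cot(\eta-\xi),\\
U(\xi)&=(2+\lambda)\bigl(\cot(\eta-\xi)+\cot\xi\bigr)-\zeta(\eta-\xi)-\zeta(\xi),\\
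L(\xi)&=\lambda\bigl(\cot(\eta-\xi)-\cot\xi\bigr)+\zeta(\eta-\xi)-\zeta(\xi),\\
\xi_Q&=\sup\{0<\xi<\eta/2:\ Q\sin\xi<\sqrt M\sin(\eta+\xi)\},
\end{aligned}
$$

and define $\xi_P$ in the same way. Note that $\xi_Q=\eta/2$ if and only if $Q\le M+\sqrt M$.

**Definition 1.2.** Let $\mathcal K$ be the convex set of all $(x,y)\in\mathcal T$ that satisfy

$$
\begin{aligned}
\left(1+\tfrac\lambda2-|x|\right)\omega(\xi)+y\,\omega(\eta-\xi)&\ge U(\xi)&&\text{for }0<\xi<\eta/2,\\
\left(\tfrac\lambda2+x\right)\omega(\xi)+(1-y)\,\omega(\eta-\xi)&\ge L(\xi)&&\text{for }0<\xi<\xi_P,\\
\left(\tfrac\lambda2-x\right)\omega(\xi)+(1-y)\,\omega(\eta-\xi)&\ge L(\xi)&&\text{for }0<\xi<\xi_Q.
\end{aligned}
$$

The *arctic curve* is the part of $\partial\mathcal K$ in the interior of $\mathcal T$.

**Theorem 1.3.** *For every $\varepsilon>0$, the following statements hold with $\mathbb P$-probability tending to $1$.*

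1. *Every nonzero inner entry lies within distance $\varepsilon$ of $\mathcal K$.*
2. *Every point of the arctic curve lies within distance $\varepsilon$ of a nonzero inner entry.*

The two upper arcs join the midpoint of the top side to the slanted sides, and they do not depend on $R,P,Q$. For $\lambda>0$, two lower arcs start at the midpoint of the bottom side. If $Q\le M+\sqrt M$, the lower right arc does not depend on $R,P,Q$ either, and it ends tangent to the right side. For larger $Q$, it stops early and continues along its tangent line until it meets that side at a positive angle. The weight $P$ plays the same role on the left.

The formulae simplify for the straight enumeration.

**Corollary 1.4.** *The arcs are algebraic for $M=1,2,3$. For $M=1$, the index of the leftmost $1$-column, divided by $n$, converges in probability to*

$$
2+\lambda-\sqrt{\lambda^2+3\lambda+3}.
$$

*For $M=1$ and $\lambda=0$, which includes alternating sign triangles, the arctic curve is given by $x^2+|x|y+y^2=3y$.*

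For uniform alternating sign triangles, the value $2-\sqrt3$ also follows from [Agg20] and Gangl's refinement [Gan26] of the equinumerosity with matrices.

The proof is arranged as follows. In Section 2, we express refined enumerations by the top row and by the bottom row through a determinant. In Section 3, we find their asymptotics. These formulae require $P=Q=M/2$ and $R=1$, and the one for the bottom row also changes the weights in two whole columns. In Section 4, we remove these restrictions by showing that the position of the $k$th outermost path concentrates at an exponential rate that grows with $k$. Corollary 1.4 is proved in Section 5.

We write $C$ and $\delta$ for positive constants that do not depend on $n$, and $\asymp$ for equality up to a factor bounded above and below by such constants.

## 2 Refined Enumerations by the Top and Bottom Rows

### 2.1 Correspondence between trapezoids and osculating paths

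Regard the entries as vertices of a grid. An edge between two neighbouring entries is *occupied* if the partial row or column sum at this edge is $1$.

At an inner $1$, the right and lower edges are occupied. At an inner $-1$, the left and upper edges are occupied. At an inner $0$, either no edge, all four edges, or two opposite edges are occupied. In the last case, we call the vertex *straight*.

The end vertices of the rows are the bottom vertices of the noncentral columns. Their occupied edges are listed below, together with weights that are used in Section 2.2.

| | $0$-column | $11$-column | $10$-column |
|---|---|---|---|
| left end: edges | none | right | upper |
| left end: weight | $\sin(\eta-2\xi)$ | $\cos\xi$ | $\cos(\eta-\xi)$ |
| right end: edges | left | none | upper and left |
| right end: weight | $\sin(\eta+2\xi)$ | $\cos\xi$ | $\cos(\eta+\xi)$ |

At a vertex with four occupied edges, join the right edge to the lower one and the upper edge to the left one. We obtain $r(A)$ paths with steps to the left and downwards, running from the right side to the left side. They are edge-disjoint, do not cross and have distinct endpoints. Every such family comes from exactly one trapezoid.

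We look at the paths in two *frames*.

- In the *upper frame*, $(u,v)=(2n+l-2-j,\ i-1)$. The paths start on the right side $u=v$ and end on the left side $u+v=2n+l-3$.
- In the *lower frame*, $(u,v)=(j-n,\ n-i)$, and the paths are reversed. They start on the left side $u+v=0$ and end on the right side $u-v=l-1$.

In both frames, each step increases $u$ or $v$ by $1$. Number the paths $\gamma_1,\gamma_2,\dots$ starting from the side $v=0$. Then $\gamma_i$ lies in the region $v\ge i-1$. Its *initial run* consists of its steps on the line $v=i-1$, and $\ell_i\ge0$ denotes their number.

### 2.2 A determinantal formula

Put

$$
m=l-2,\qquad a(\theta)=\sin(\eta+\theta),\qquad b(\theta)=\sin(\eta-\theta),\qquad c=\sin2\eta.
$$

Attach a parameter $\xi_i$ to row $i$ and to the two columns that end at its end vertices. Attach $\chi_1,\dots,\chi_m$ to the central columns. If the two parameters at an inner vertex have sum $\theta$, its weight is $c$ for a nonzero entry, $a(\theta)$ for a straight vertex, and $b(\theta)$ otherwise. The ends of row $i$ have the weights of the table with $\xi=\xi_i$.

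Let $Z(\boldsymbol\xi;\boldsymbol\chi)$ be the total weight of all trapezoids. Write $a_{ij}=a(\xi_i+\xi_j)$ and $b_{ij}=b(\xi_i+\xi_j)$.

**Lemma 2.1.** *We have*

$$
Z(\boldsymbol\xi;\boldsymbol\chi)=\frac{\prod_i\cos\xi_i\prod_{i,j}a_{ij}b_{ij}}{\prod_{i<j}\sin^2(\xi_i-\xi_j)}\;
\det_{1\le i,j\le n}\left(\frac{\prod_ka(\xi_i+\chi_k)}{b_{ij}}+\frac{\prod_kb(\xi_i+\chi_k)}{a_{ij}}\right).
\tag{2.1}
$$

Determinants of this kind appear in [ABF20] for triangles and, in other variables and with equal $\chi_k$, in [Fis19, Hön20]. Behrend and Fischer have also announced a six-vertex treatment of trapezoids. We prove the version that we need, using the eigenbasis idea of Maillet and Sanchez de Santos [MS00].

*Proof.* Let $\check R(\theta)$ act on the occupations of two adjacent parallel edges, with rows ordered downwards and columns ordered leftwards. It fixes $00$ and $11$, and it acts on $10,01$ by

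$$
\frac1{\sin(2\eta-\theta)}\begin{pmatrix}c&\sin\theta\\ \sin\theta&c\end{pmatrix}.
$$

Then $\check R(\theta)\check R(-\theta)=1$. By the Yang–Baxter equation, $\check R(\xi_2-\xi_1)$ can be moved along two adjacent lines with parameters $\xi_1,\xi_2$, exchanging these parameters.

It can also be moved around the right side. Consider the right ends of two consecutive rows and the inner vertex adjacent to both. These three vertices define a map $K(\xi_1,\xi_2)$ from two vertical edges to two horizontal edges. With $\theta=\xi_2-\xi_1$, it satisfies the reflection equation

$$
\check R(\theta)K(\xi_1,\xi_2)=K(\xi_2,\xi_1)\check R(\theta).
$$

Indeed, by $\check R(\theta)\check R(-\theta)=1$ and the exchange of indices, the nontrivial entries of this equation reduce to the identities

$$
\begin{aligned}
a_{12}\cos\xi_2+\sin\theta\cos(\eta+\xi_2)&=a_{22}\cos\xi_1,\\
a_{12}\cos(\eta+\xi_2)+\sin\theta\cos\xi_2&=a_{22}\cos(\eta+\xi_1),\\
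c\,a_{11}+b_{12}\sin\theta&=a_{12}\sin(2\eta-\theta).
\end{aligned}
$$

Write $Z=\mathcal L\,D(\chi_1)\cdots D(\chi_m)\,\mathcal R$. Here $D(\chi)$ is the transfer matrix of a central column, and the vectors $\mathcal L,\mathcal R$ are the partition functions of the first and the last $n$ columns. All three are indexed by sets of occupied rows. By the above, $\check R(\xi_{i+1}-\xi_i)$ exchanges $\xi_i$ and $\xi_{i+1}$ in $\mathcal R$, and conjugation by it does the same in $D(\chi)$. Its inverse exchanges them in $\mathcal L$, since reflecting a trapezoid complements the horizontal occupations and negates all parameters.

Paths only move downwards, so $D(\chi)$ is triangular. Its diagonal entries are

$$
\Lambda_I(\chi)=\prod_{i\in I}a(\xi_i+\chi)\prod_{j\notin I}b(\xi_j+\chi),
$$

which are distinct for generic parameters. If we use the matrices $\check R$ to move the rows of $I$ to the bottom, the state in which these rows are occupied is a right eigenvector. If we move them to the top, it is a left eigenvector. Transporting these states back gives eigenvectors $e_I$ and $e^I$ that do not depend on $\chi$.

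In the product $e^Ie_I$, each row of $I$ crosses each row outside $I$ once, and every crossing must move an occupied edge up. Hence

$$
e^Ie_I=\prod_{i\in I,\ j\notin I}\frac{\sin(\xi_i-\xi_j)}{\sin(2\eta-\xi_i+\xi_j)}.
$$

After the respective reordering, each of $\mathcal Le_I$ and $e^I\mathcal R$ is the weight of a single configuration, in which all paths are horizontal. Inserting $1=\sum_Ie_Ie^I/(e^Ie_I)$ therefore gives

$$
Z=\prod_i\cos\xi_i\sum_I\prod_{i,j\in I}a_{ij}\prod_{i,j\notin I}b_{ij}\prod_{i\in I,\ j\notin I}\frac{a_{ij}b_{ij}\sin(2\eta-\xi_i+\xi_j)}{\sin(\xi_i-\xi_j)}\prod_k\Lambda_I(\chi_k).
$$

This is the expansion of (2.1) by linearity in the rows. Each term of that expansion is evaluated by the Cauchy determinant $\det(1/\sin(x_i-\xi_j))$, with $x_i=\eta-\xi_i$ for $i\in I$ and $x_i=\pi-\eta-\xi_i$ otherwise. ∎

### 2.3 Generating functions of the initial runs

A trapezoid has $2\mu+p+q$ nonzero inner entries and $n$ noncentral $0$-columns. Hence, if all parameters vanish, its weight is proportional to $M^\mu(M/2)^{p+q}$. Denote the resulting probability measure by $\mathbb P_0$.

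Fix $0<\xi<\eta/2$ and put $X(\xi)=a(\xi)/b(\xi)$, so that $(\log X)'=\omega$. In the upper frame, put $\nu_\xi=\mathbb P_0$. In the lower frame, obtain the probability measure $\nu_\xi$ from $\mathbb P_0$ by using the weights $a(\xi),b(\xi),c$ at the inner vertices of the columns $n$ and $n+l-1$. We call these the *modified columns*.

Let $Z_0$, $Z_1$ and $Z_2$ be the values of $Z$ at zero, at $\xi_1=\xi$, and at $\chi_1=\chi_m=\xi$, respectively, with all other parameters zero.

**Lemma 2.2.** *We have*

$$
\mathbb E_{\nu_\xi}X(\xi)^{\ell_1}\asymp
\begin{cases}
(b(0)/b(\xi))^{2n+l}\,Z_1/Z_0&\text{in the upper frame},\\
(b(0)/b(\xi))^{l}\,Z_1/Z_2&\text{in the lower frame, if }l\ge4.
\end{cases}
$$

*Proof.* All weights involved are positive. For $\xi_1=\xi$, only the top row changes, and its weight is $\asymp b(\xi)^{2n+l}X(\xi)^{\ell_1}$. This proves the first formula.

Since (2.1) is symmetric in $\boldsymbol\xi$, we may also compute $Z_1$ with $\xi_n=\xi$. This modifies the two columns and gives the bottom row a weight $\asymp b(\xi)^lX(\xi)^{\ell_1}$. It remains to show that the normalising constant of $\nu_\xi$ is $\asymp Z_2$.

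Consider the partition function of the first $n-1$ rows as a vector indexed by the states of the $l$ edges below them. A state can be completed by a bottom row exactly when it has at most one occupied edge, and then in one or two ways. So both constants are $\asymp b(0)^l$ times the $1$-norm of this vector on these states. Moving each modified column one place inwards multiplies the vector by two commuting matrices $\check R(\pm\xi)$. These preserve the number of occupied edges, and they and their inverses have bounded norm. ∎

## 3 Asymptotics of the Refined Enumerations

Define

$$
\mathfrak h=2+\lambda-U/\omega\quad\text{in the upper frame},\qquad \mathfrak h=\lambda-L/\omega\quad\text{in the lower frame}.
$$

Whenever we work in the lower frame, we assume $\lambda>0$. For $\lambda=0$ we have $L=0$, and the last two families of inequalities in Definition 1.2 hold on all of $\mathcal T$.

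**Theorem 3.1.** *In both frames and for $0<\xi<\eta/2$,*

$$
\lim_{n\to\infty}\frac1n\log\mathbb E_{\nu_\xi}X(\xi)^{\ell_1}=F(\xi):=\int_0^\xi\mathfrak h(\theta)\,\omega(\theta)\,d\theta .
$$

We turn the determinant into a log-gas, as Zinn-Justin [ZJ00] and Gorin and Liechty [GL25] did for the square. The possible detachment of one particle is treated as in the work of Guionnet and Maïda [GM05].

### 3.1 Transformation into an integral

Put $N=n+m$ and $\kappa=\pi/2-\eta$, so that $a(\theta)=\cos(\theta-\kappa)$ and $b(\theta)=\cos(\theta+\kappa)$. For $|\theta+\chi_k|<\pi/2$, we have

$$
\prod_{k=0}^m\frac1{\cos(\theta+\chi_k)}=\int_{\mathbb R}\frac{e^{s\theta}\,d(s)\,ds}{e^{\pi s/2}+(-1)^me^{-\pi s/2}},\qquad
d(s)=\sum_{k=0}^m\frac{e^{s\chi_k}}{\prod_{j\ne k}\sin(\chi_k-\chi_j)}.
\tag{3.1}
$$

To see this, take the inverse Laplace transform of the left side and shift the contour by $\pi$. By Lagrange interpolation in the variables $e^{2\mathrm i\chi_k}$, the function $d$ vanishes at the $m$ zeros of

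$$
\Pi(s)=\prod_{j=1}^m\bigl(s-\mathrm i(m+1-2j)\bigr).
$$

For $\mathbf s\in\mathbb R^n$, let $\mathbf t\in\mathbb C^N$ consist of $\mathbf s$ followed by these zeros. Put

$$
\mathcal B_{\mathbf t}(\boldsymbol\theta)=\frac{\det(e^{t_i\theta_j})}{\prod_{i<j}\sin(\theta_j-\theta_i)},\qquad
\Phi_{\mathbf t}(\xi)=\frac1{2\pi \mathrm i}\oint\frac{e^{\xi s}\,ds}{\prod_j(s-t_j)},
$$

where the contour encloses all poles. Define $\mathcal B_{\mathbf s}$ and $\Phi_{\mathbf s}$ in the same way.

Extract $\prod_k(ab)(\xi_i+\chi_k)$ from row $i$ of (2.1), apply (3.1) with $\chi_0=\xi_j$ and $\theta=\xi_i\pm\kappa$, and use Andréief's identity. Up to a constant independent of $\boldsymbol\xi$ and $\boldsymbol\chi$, we find that $Z$ equals

$$
\prod_i\cos\xi_i\prod_{i,j}a_{ij}b_{ij}\prod_{i,k}(ab)(\xi_i+\chi_k)
\int_{\mathbb R^n}\mathcal B_{\mathbf s}(\boldsymbol\xi)\,\mathcal B_{\mathbf t}(\boldsymbol\xi,\boldsymbol\chi)\prod_j\frac{\cosh\kappa s_j\;ds_j}{e^{\pi s_j/2}+(-1)^me^{-\pi s_j/2}}.
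$$

To identify the factor $\mathcal B_{\mathbf t}$, replace the column of $\xi_j$ in its numerator by the combination $d(t_i)$. The matrix becomes block triangular, and its $m\times m$ block has a determinant proportional to $\prod_{j<k}\sin(\chi_k-\chi_j)$.

The value $\mathcal B_{\mathbf t}(0)$ is proportional to the Vandermonde determinant of $\mathbf t$. Taking confluent limits and multiplying by the matrix $\bigl(t_i^j/\prod_{k\ne i}(t_i-t_k)\bigr)$ gives

$$
\frac{\mathcal B_{\mathbf t}(\xi,0,\dots)}{\mathcal B_{\mathbf t}(0)}=\frac{(N-1)!\,\Phi_{\mathbf t}}{\sin^{N-1}\xi},\qquad
\frac{\mathcal B_{\mathbf t}(\xi,\xi,0,\dots)}{\mathcal B_{\mathbf t}(0)}=\frac{(N-1)!\,(N-2)!\,(\Phi_{\mathbf t}'^2-\Phi_{\mathbf t}\Phi_{\mathbf t}'')}{\sin^{2N-4}\xi}.
$$

Let $\mathbf E$ denote the mean with respect to the density proportional to

$$
\prod_{i<j}(s_i-s_j)^2\prod_jf(s_j),\qquad f(s)=\frac{\Pi(s)\cosh\kappa s}{e^{\pi s/2}+(-1)^me^{-\pi s/2}}>0.
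$$

With $\rho=a(\xi)b(\xi)/\sin^2\eta$, we obtain

$$
\begin{aligned}
Z_1/Z_0&\asymp(\rho/\sin\xi)^{2n+l}\,(n-1)!\,(N-1)!\ \mathbf E[\Phi_{\mathbf s}\Phi_{\mathbf t}],\\
Z_2/Z_0&\asymp\rho^{2n}(\sin\xi)^{-2N}\,(N-1)!\,(N-2)!\ \mathbf E[\Phi_{\mathbf t}'^2-\Phi_{\mathbf t}\Phi_{\mathbf t}''].
\end{aligned}
\tag{3.2}
$$

### 3.2 The equilibrium measure

The points $x_j=s_j/n$ form a log-gas with potential $V_n(x)=-\frac1n\log(n^{-m}f(nx))$. Riemann sums show that $|V_n-V|\le o(1)\log(2+|x|)$ uniformly in $x$, where

$$
V(x)=\eta|x|-\Omega_\lambda(x),\qquad \Omega_\lambda(x)=\frac12\int_0^\lambda\log(x^2+t^2)\,dt.
$$

Let $\varrho$ be the equilibrium measure of $V$. It is the unique compactly supported probability measure of finite energy for which $V-2\Omega$ is minimal on the support, where $\Omega(x)=\int\log|x-t|\,\varrho(dt)$. Let $\beta$ be the right end of the support, and put

$$
G(z)=\int\frac{\varrho(dt)}{z-t},\qquad B(z)=\arctan\frac\lambda z,\qquad \widetilde G=\eta-B-G.
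$$

For $x>0$, we have $\Omega_\lambda'=B$ and $V'=\eta-B$.

**Lemma 3.2.** *For $\lambda>0$, the number $T$ in (1.1) exists and is unique. For all $\lambda\geq0$, we have $G(\beta)=\widetilde G(\beta)\le\eta/2$. On $[\beta,\infty)$, the function $G$ decreases to $0$, the function $\widetilde G$ increases to $\eta$, and*

$$
\zeta(G(x))=\zeta(\widetilde G(x))=x.
$$

*Proof.* For $\lambda=0$, the function $G(z)=\frac\eta\pi\arcsin\frac{\pi}{\eta z}$ satisfies the equilibrium conditions, and the claims follow.

Let $\lambda>0$ and put $\tau=\pi-2\eta$. The function $z(w)$ is a rescaling of $1/\mathrm{sn}$. It is odd, has period $2\pi\mathrm i$, and changes sign under $w\mapsto w+T$. It maps the cylinder $|\mathrm{Re}\,w|<T/2$ conformally onto the complement of $\pm[\alpha,\beta]$, where $\alpha=z(T/2+\pi\mathrm i)$ and $\beta=z(T/2)$. The half $0<\mathrm{Im}\,w<\pi$ is mapped to the lower half-plane.

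The positive number $\mathrm iz(\mathrm i\tau)$ is continuous in $T$. As $T\to0$, it tends to $0$, since $\phi'(0)\sim\eta/T$ and the series in (1.1) is exponentially small. As $T\to\infty$, it tends to $\infty$, since $\phi'(0)\to0$ and the series tends to $\frac12\coth(w/2)$. Thus a solution $T$ exists.

We show that the function defined by $G(z(w))=\phi(w)$ belongs to $\varrho$. Each summand of $\phi'$ has integral $0$ around the cylinder, so $G$ is single-valued. It is odd, and $G(z)\sim1/z$ at infinity. For $0<t<\pi$, we have

$$
\mathrm{Im}\,\phi(s+\mathrm it)=\frac14\sum_{j\text{ odd}}\log\frac{\cosh(s-jT)-\cos(t+\tau)}{\cosh(s-jT)-\cos(t-\tau)}>0 .
$$

So $G$ is the Stieltjes transform of a symmetric probability measure on $\pm[\alpha,\beta]$ with bounded density. Next, we claim that

$$
\phi(w)+\phi(T-w)=\eta-B(z(w)).
\tag{3.3}
$$

The derivatives of both sides are even elliptic functions that change sign under $w\mapsto w+T$. Their only poles are simple and lie at the translates of $\pm\mathrm i\tau$, and both have residue $\mathrm i/2$ at $\mathrm i\tau$. Hence they agree, and (3.3) follows from $\phi(T)=\eta$.

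On the line $\mathrm{Re}\,w=T/2$, equation (3.3) says that the two boundary values of $G$ have sum $V'$. So $V-2\Omega$ is constant on the support. Elsewhere on the positive axis, its derivative is $\phi(T-w)-\phi(w)$. This is positive on $(\beta,\infty)$, because $\phi'>0$ on $\mathbb R$. It is negative on $(0,\alpha)$, because $\phi'<0$ on $\mathbb R+\pi\mathrm i$.

The measure is therefore $\varrho$. The ratio $\alpha/\beta$ determines $T$, so $T$ is unique. The remaining claims follow from $\widetilde G(z(w))=\phi(T-w)$. ∎

### 3.3 Proof of Theorem 3.1

We use two standard properties of log-gases.

First, the empirical mean of a continuous function of at most logarithmic growth differs from its $\varrho$-mean by more than a given $\varepsilon$ with probability at most $e^{-\delta n^2}$. This follows from the large deviation principle for the empirical measure [AGZ10, Theorem 2.6.1]. Since $V$ grows linearly, both the test function and the error $V_n-V$ can be absorbed into the potential.

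Second, $x_{\max}=\max_jx_j$ satisfies a large deviation principle with speed $n$. The rate is infinite below $\beta$ and equals

$$
J(x)=\int_\beta^x(\widetilde G-G)\qquad\text{for }x\ge\beta.
$$

Moreover, $x_{\max}$ exceeds $x>0$ with probability at most $e^{-n(\eta x-C\log(2+x))}$; compare [BG13, Proposition 2.1].

The usual derivation of the second property from the first applies to $V_n$. The one-particle density is proportional to $e^{-nV_n(x)}$ times the mean of $\prod_j(x-x_j)^2$ in the gas of $n-1$ particles. Truncating the logarithm bounds this product above by $\exp n(2\Omega(x)-V(x)+o(1))$. Jensen's inequality gives the matching lower bound on average over short intervals.

Next, we estimate the functions $\Phi$. For $x\ge\beta$, define

$$
\Psi_0(x)=\min_{z\ge x}\bigl(\xi z-\Omega(z)\bigr),\qquad \Psi_1(x)=\min_{z\ge x}\bigl(\xi z-\Omega(z)-\Omega_\lambda(z)\bigr).
$$

The two functions being minimised are convex, with derivatives $\xi-G$ and $\xi-\eta+\widetilde G$. The second derivative in this list vanishes at $z=\zeta(\eta-\xi)>\beta$.

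Consider configurations whose empirical measures tend to $\varrho$ in the above sense and for which $x_{\max}\to x$. We integrate over a vertical line $\mathrm{Re}\,s=nz$ with $z>x$. On this line, each $|s-s_j|$ increases with $|\mathrm{Im}\,s|$. Furthermore, $\log|\Pi(s)|$ equals $\frac12\int_{-m}^m\log|s-\mathrm it|\,dt+O(1)$, and this integral increases with $|\mathrm{Im}\,s|$ too. It follows that

$$
|n^n\Phi_{\mathbf s}|\le e^{n\Psi_0(x)+o(n)},\qquad |n^N\Phi_{\mathbf t}^{(k)}|\le e^{n\Psi_1(x)+o(n)}\quad(k=0,1,2).
\tag{3.4}
$$

If the minimum is attained at some $z>x$, we place the line through the real saddle point, which is nondegenerate. Laplace's method then shows that $\Phi$ is positive and attains the bound in (3.4). In this case we also have $\Phi'^2-\Phi\Phi''\asymp n\Phi^2$. Indeed, this expression is the double integral for $\Phi^2$ with the extra factor $\frac12(\mathrm{Im}\,s-\mathrm{Im}\,s')^2$.

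The bound for $\Phi_{\mathbf s}$ is also attained if the minimum is at $z=x$. Let $\mathbf s'$ be $\mathbf s$ without its largest entry. Then

$$
\Phi_{\mathbf s}(\xi)=\int_0^\xi e^{nx_{\max}(\xi-\theta)}\,\Phi_{\mathbf s'}(\theta)\,d\theta,
$$

and the integrand is positive. It suffices to restrict $\theta$ to a short interval just below $G(x)$, where the saddle point estimate applies.

We now apply Varadhan's lemma. Large values of $x_{\max}$ and atypical empirical measures are negligible: the line $z=\max(x_{\max},0)+1$ bounds each left side of (3.4) by $e^{Cn+n\xi z}$, and $2\xi<\eta$.

For the first mean in (3.2), we maximise $\Psi_0+\Psi_1-J$ over $x\ge\beta$. The derivative is

$$
\max(G,\xi)-\min(\widetilde G,\eta-\xi).
$$

So the maximiser is unique. It is $\beta$ if $\xi\le G(\beta)$, and $\zeta(\xi)$ otherwise. For the second mean, we maximise $2\Psi_1-J$. Its derivative is $\max(G-\widetilde G,\ 2\xi-\eta-B)$, which is negative for $x>\beta$. So the maximiser is $\beta$.

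In each case, the maximiser is smaller than $\zeta(\eta-\xi)$. Near it, the integrand is positive and attains the bound. By (3.4), all other configurations contribute exponentially less. Thus the exponential growth rates of

$$
n^{n+N}\,\mathbf E[\Phi_{\mathbf s}\Phi_{\mathbf t}]\qquad\text{and}\qquad n^{2N}\,\mathbf E[\Phi_{\mathbf t}'^2-\Phi_{\mathbf t}\Phi_{\mathbf t}'']
$$

exist. By Lemma 3.2, their derivatives in $\xi$ are $\zeta(\xi)+\zeta(\eta-\xi)$ and $2\zeta(\eta-\xi)$.

By (3.2) and Lemma 2.2, the limit in Theorem 3.1 exists, and its derivative is

$$
\begin{aligned}
&(2+\lambda)\bigl(\cot(\eta+\xi)-\cot\xi\bigr)+\zeta(\xi)+\zeta(\eta-\xi)&&\text{in the upper frame},\\
&\lambda\bigl(\cot(\eta+\xi)+\cot\xi\bigr)+\zeta(\xi)-\zeta(\eta-\xi)&&\text{in the lower frame}.
\end{aligned}
$$

Both expressions equal $\mathfrak h\omega$. The limit tends to $0$ with $\xi$ because $0\le\ell_1\le Cn$. ∎

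## 4 The Outermost Paths

Fix a frame and $0<\xi<\eta/2$. Put

$$
X=X(\xi),\qquad Y=X(\eta-\xi),\qquad \sigma=\frac{\omega(\eta-\xi)}{\omega(\xi)},\qquad g=u-\sigma v.
$$

Then $1<X<1+\sqrt M<Y$ and $(X-1)(Y-1)=M$. As $\xi$ runs from $0$ to $\eta/2$, the number $\sigma$ decreases from $\infty$ to $1$.

We call $u+v$ the *time*. All paths start with $g\le0$. In the upper frame, $g\le0$ on the whole right side. In the lower frame, the right side has the largest available value of $g$ at each time, and this value decreases with time.

Define

$$
h_i=h_i(\xi)=\max\Bigl(0,\ \max_{\gamma_i}g\Bigr),\qquad I_i=I_i(\xi)=\frac1n\int_0^\xi h_i(\theta)\,\omega(\theta)\,d\theta,
$$

with $h_i=0$ if $\gamma_i$ does not exist. Whenever $\gamma_{i+1}$ visits a vertex, $\gamma_i$ either has at least as large a value of $g$ at the same time, or it has already ended on the right side at a larger value. Hence $h_1\ge h_2\ge\cdots$.

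For a probability measure $\nu$, let $\nu^{k,\xi}$ be $\nu$ reweighted by $X(\xi)^{\ell_1+\dots+\ell_k}$. We consider two kinds of measures:

- **(A)** the measure $\mathbb P$, for which we put $k=0$;
- **(B)** the measures $\nu^{k,\xi}$, where $\nu=\mathbb P_0$ or $\nu=\nu_{\xi_0}$ with $0<\xi_0<\eta/2$.

In case (B), we have $Q=M/2$ and thus $\xi_Q=\eta/2$.

For fixed $K$, at most $e^{Cn}$ trapezoids have $r\le K$, whereas $(n+1)!$ trapezoids have no $-1$. The event $r\le K$ therefore has superexponentially small probability under all these measures, and we discard it whenever needed.

### 4.1 Replacing pieces of paths

Consider a piece of $\gamma_i$ with $\alpha$ horizontal and $\beta$ vertical steps. If no other path is present, then up to a bounded factor it contributes the following to the weight:

- $\sqrt M$ for each turn;
- $Q/M$ for each contact with the right side;
- $X$ for each step of the initial run, if $i\le k$;
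- $X(\xi_0)$ for each vertical step in a modified column.

The *mass* of the piece is this product divided by $X^\alpha Y^\beta$. A contact with another path multiplies the true weight by $1/M\le1$, apart from a bounded total correction in the modified columns.

**Lemma 4.1.**

(a) *Consider the pieces that avoid the right side, or all pieces if $\xi<\xi_Q$. Their total mass is polynomially bounded in $n$. For every $\varepsilon>0$, those along which $g$ varies by at least $\varepsilon n$ outside the initial run have total mass at most $e^{-\delta n}$ for large $n$.*

(b) *For every $\delta'>0$, there is a $W$ with the following property for large $n$. Take a strip $\theta-W\le g\le\theta$ or $\theta\le g\le\theta+W$ in the lattice, disregarding the sides. Take two of its vertices with $|g-\theta|\le\sigma$, the second reachable from the first in $O(n)$ steps. Then the pieces that join them within the strip have total mass at least $e^{-\delta'n}$. The same bound holds for pieces that follow the strip until they first meet a given line $u\pm v=\mathrm{const}$ at distance $O(n)$ ahead.*

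*Proof.* Consider the random walk that repeats a horizontal step with probability $1/X$, repeats a vertical step with probability $1/Y$, and turns otherwise. Since $(X-1)(Y-1)=M$, it gives a piece a probability $\asymp M^{\#\mathrm{turns}/2}X^{-\alpha}Y^{-\beta}$. Its mean run lengths are $X/(X-1)$ and $Y/(Y-1)$. Their ratio is $\sigma$, so $g$ has no drift. The Chernoff bound now gives (a) for pieces that carry only the weights of their turns.

The initial run has mass at most $1$ for each length. In a modified column, a piece has at most one vertical run, whose mass decays exponentially with its length because $X(\xi_0)<Y$.

It remains to treat the part between the first and the last contact with the right side. It is a sequence of prime Dyck paths. Their generating function $E$, with weight $t=1/(XY)$ per pair of steps and $M$ per valley, satisfies

$$
E(1-ME)=t\bigl(1-(M-1)E\bigr).
$$

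For $X<1+\sqrt M$, the series converges to the smaller root, which is $E=(X-1)/(MX)$. So one excursion from the side has total mass

$$
QE=\frac{Q\sin\xi}{\sqrt M\sin(\eta+\xi)}.
\tag{4.1}
$$

If $\xi<\xi_Q$, this is less than $1$ and remains so for slightly larger $t$. The mass of this part therefore decays exponentially with its length. A piece consists of boundedly many parts of the kinds considered, which proves (a).

For (b), use blocks of $L$ steps and take $W=8\sigma L$. Suppose that $g$ is within $1+\sigma$ of the middle of the strip. By the local limit theorem, the same holds after one block with probability at least $1/(C\sqrt L)$. In between, the walk cannot leave the strip. We concatenate such blocks and attach the ends by boundedly many steps; for ends at bounded distance, a single staircase suffices. For large $L$, this gives the bound. ∎

We use Lemma 4.1 through the following *replacement principle*. Suppose that every configuration in some event contains a piece with a large variation as in (a). Suppose that this piece can be replaced by any member of a family as in (b), without contacts with other paths in its interior and without decreasing $X^\alpha Y^\beta$. Then the event has exponentially small probability.

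Indeed, there are polynomially many choices of an integer level $\theta$ and of the ends. Fix these and the rest of the configuration, and compare the total weights before and after the replacement, with $\delta'<\delta$. The argument remains valid conditionally on all other paths.

### 4.2 The tangent property

Let $\mathcal F_K$ denote the paths $\gamma_{K+1},\gamma_{K+2},\dots$

**Lemma 4.2.** *Fix $K\ge k$ and $\varepsilon>0$. In the lower frame, assume $\xi<\xi_Q$. Conditionally on $\mathcal F_K$, and uniformly in its nonempty values, the inequalities*

$$
h_1\le h_{K+1}+\varepsilon n\qquad\text{and}\qquad |\ell_i-h_{K+1}|\le\varepsilon n\quad(1\le i\le k)
$$

*hold with probability tending to $1$, in both cases (A) and (B).*

*Proof.* We first show that no path overshoots the next one. Suppose that $h_i>h_{i+1}+\varepsilon n$ for some $i\le K$, and put $\theta=\lfloor h_{i+1}+\varepsilon n/2\rfloor$. Take a maximal stretch of $\gamma_i$ with $g>\theta$ that contains a maximum of $g$. Include the vertex before it and, if there is one, the vertex after it.

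Suppose that the stretch returns to the level $\theta$. Then $g$ falls along it by $\varepsilon n/2$, necessarily outside the initial run. Replace it by a piece in the strip $\theta-W\le g\le\theta$. At each interior time, the new piece has a smaller value of $g$ than the old one, and it has $g>h_{i+1}\ge0$. So it meets neither another path nor the right side, and the replacement principle applies.

Suppose instead that the stretch ends on a slanted side. Replace it by a piece that follows the same strip until it meets that side. This happens inside the trapezoid, because $\gamma_{i+1}$ ends on the same side at a smaller value of $g$. In the upper frame, this move of the endpoint trades horizontal steps for vertical ones. In the lower frame, it adds steps of both kinds. Since $Y>X>1$, the factor $X^\alpha Y^\beta$ grows exponentially with the distance moved.

If the old endpoint has $g\le\theta+\varepsilon n/4$, the replacement principle applies as before. Otherwise, we combine the exponential gain with the polynomial bound of Lemma 4.1(a). As $\varepsilon$ is arbitrary, the first inequality follows.

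We turn to the initial runs, which concern only case (B). Say that $\gamma_i$ has an *$\varepsilon$-rise* if it visits a vertex $e$ and later a vertex $e'$, both at or after the end of its initial run, such that

$$
g(e')\ge\max(g(e),0)+\varepsilon n.
$$

An empty initial run is taken to end at the first vertex. We prove by induction on $i\le k$ that an $\varepsilon$-rise has exponentially small probability for every $\varepsilon>0$.

Suppose that $\gamma_i$ has an $\varepsilon$-rise, and put $\theta=\lfloor g(e')-\varepsilon n/2\rfloor$. If $i>1$, we may assume that $\gamma_{i-1}$ has no $\varepsilon/4$-rise. This path has a value at least $g(e')$ at the time of $e'$, or at its end if that comes earlier. So, up to that time, each of its vertices lies on the line $v=i-2$ or has $g\ge\theta+\varepsilon n/4$. Up to that time, the strip $\theta\le g\le\theta+W$ also avoids the right side.

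Take the maximal stretch of $\gamma_i$ with $g<\theta$ that contains $e$, again with its neighbouring vertices. It ends before $e'$, and along it $g$ rises by at least $\varepsilon n/2-1$ outside the initial run. If it begins at the level $\theta$, replace it by a piece in the strip.

Otherwise, the stretch begins at the start of $\gamma_i$. Replace it by a piece that starts at the side on the line $v=i-1$, follows this line until $g\ge\theta$, and then follows the strip. The run along the line has mass $1$. The change of the starting vertex does not decrease $X^\alpha Y^\beta$, again because $Y>X>1$.

In both cases, the new piece avoids $\gamma_{i-1}$. It also avoids $\gamma_{i+1}$, because each of its interior vertices has $v=i-1$ or a larger value of $g$ than the old stretch. The replacement principle completes the induction.

Without an $\varepsilon$-rise, we have $h_i\le\ell_i+\varepsilon n$. We always have $\ell_i\le h_i+O(1)$. Together with the first inequality, this proves the second. ∎

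The derivative of $\log\mathbb E_\nu[X^{\ell_1+\dots+\ell_k}\mid\mathcal F_K]$ in $\xi$ is $\omega(\xi)$ times the conditional mean of $\ell_1+\dots+\ell_k$ under $\nu^{k,\xi}$. Lemma 4.2 and bounded convergence therefore give, for $\nu$ as in (B),

$$
\mathbb E_\nu\bigl[X^{\ell_1+\dots+\ell_k}\mid\mathcal F_K\bigr]=\exp\bigl(knI_{K+1}+o(n)\bigr)
\tag{4.2}
$$

uniformly in $\mathcal F_K$. In the same way, $I_1-I_{K+1}\to0$ in probability under $\mathbb P_0$. This also holds under $\mathbb P$, provided $\xi<\xi_Q$ in the lower frame.

### 4.3 Stability under changes of measure

For a fixed $j\in\mathbb Z$, let $\mathbb P_j$ be the measure $\mathbb P_0$ for trapezoids with $j$ rows removed at the side $v=0$. Thus the parameters are $(n-j,l)$ in the upper frame and $(n-j,l+2j)$ in the lower frame. As in [Agg20], we use the monotonicity of the model.

**Lemma 4.3.** *For $i\ge1$, the variable $I_{k+i}$ under $\mathbb P_j^{k,\xi}$ is stochastically dominated by $I_i+o(1)$ under $\mathbb P_{j+k}$.*

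*Proof.* Consider the faces between consecutive rows, including the triangles at the slanted sides, together with one face above and one face below the trapezoid. Let $H$ assign to each face the number of paths that separate it from the side $v=0$.

All constraints on $H$ are bounds on differences of two of its values. So these functions form a distributive lattice. The statistics $p$ and $q$ are linear in $H$. An inner entry is linear in the four surrounding heights, and in the upper frame its absolute value is

$$
1-|H_{SE}-H_{NW}-1|-|H_{NE}-H_{SW}|.
$$

In the lower frame, $H$ is replaced by $-H$ in this formula. Hence $\mu=\frac12\sum(|A_{i,j}|-A_{i,j})$ is a supermodular function of $H$. Since $M\ge1$, the measure $\mathbb P_j$ satisfies the FKG lattice condition. By Holley's inequality [Hol74], its conditional law given $H$ on a set of faces is stochastically increasing in the given values.

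The numbers $\ell_1,\dots,\ell_k$ are determined by $H$ on the first $k$ rows of faces. So $\mathbb P_j^{k,\xi}$ is dominated by $\mathbb P_j$ conditioned on $H$ being maximal there. Under this condition, each of $\gamma_1,\dots,\gamma_k$ runs along a whole row, and the remaining rows have the law $\mathbb P_{j+k}$. Finally, $I_{k+i}$ is increasing in $H$, and the shift of the origin changes it by $o(1)$. ∎

Put $\xi_*=\eta/2$ in the upper frame and $\xi_*=\xi_Q$ in the lower frame.

**Theorem 4.4.** *Under $\mathbb P$, we have $h_1(\xi)/n\to\mathfrak h(\xi)$ in probability for $0<\xi<\xi_*$.*

*Proof.* Let $m_j$ be a median of $I_1(\xi)$ under $\mathbb P_j$, and write $\Sigma=\ell_1+\dots+\ell_k$. We claim that, for all fixed $j$, $k$ and $\varepsilon$,

$$
\mathbb P_j\bigl(I_{k+1}\notin[m_{j-k}-\varepsilon,\ m_{j+k}+\varepsilon]\bigr)\le e^{-k\varepsilon n+o(n)}.
\tag{4.3}
$$

By Lemma 4.3, we have $I_{k+1}\le m_{j+k}+o(1)$ with $\mathbb P_j^{k,\xi}$-probability at least $1/2$. With (4.2), this gives

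$$
\mathbb E_jX^\Sigma\le e^{knm_{j+k}+o(n)}.
$$

A second use of (4.2) and Markov's inequality bound the upper tail in (4.3).

Next, we have $I_{2k+1}\ge m_{j-k}-o(1)$ with $\mathbb P_{j-k}$-probability at least $1/3$. Hence $\mathbb E_{j-k}X^\Sigma\ge e^{knm_{j-k}-o(n)}$. By Lemma 4.3 and (4.2),

$$
\mathbb P_j(I_{k+1}\le m_{j-k}-\varepsilon)\le\mathbb P_{j-k}^{k,\xi}\bigl(I_{2k+1}\le m_{j-k}-\varepsilon+o(1)\bigr)\le e^{-k\varepsilon n+o(n)}.
$$

This proves (4.3).

On trapezoids of any of these sizes, the densities of $\nu_\xi$ and of $\mathbb P$ with respect to $\mathbb P_0$ are at most $e^{Cn}$. So are $X^{\ell_1}$ and $e^{nI_1}$. Here $C$ does not depend on $j$ or $k$. Choose $k$ with $k\varepsilon>2C$. Then the exceptional event in (4.3) remains negligible after multiplication by a density and by one of the other two factors.

Apply (4.2) to $\nu_\xi$, with one reweighted path and $K=k$. It gives $\mathbb E_{\nu_\xi}X^{\ell_1}=\mathbb E_{\nu_\xi}e^{nI_{k+1}+o(n)}$. Theorem 3.1, for trapezoids with $j$ rows removed, now yields

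$$
m_{j-k}-\varepsilon-o(1)\le F(\xi)\le m_{j+k}+\varepsilon+o(1).
$$

Since $j$ and $\varepsilon$ are arbitrary, $m_j\to F(\xi)$ for every $j$.

By (4.3) with $j=0$, we have $|I_{k+1}-F(\xi)|\le2\varepsilon$ with $\mathbb P$-probability tending to $1$. Since $I_1-I_{k+1}\to0$, it follows that $I_1(\xi)\to F(\xi)$ in probability for every $\xi<\xi_*$. The function $h_1$ is nondecreasing in $\xi$, and $\mathfrak h$ is continuous. Taking difference quotients completes the proof. ∎

### 4.4 Proof of Theorem 1.3

In coordinates scaled by $n$, the inequality $u-\sigma v\le\mathfrak h(\xi)$ is the inequality of Definition 1.2 for the upper left corner in the upper frame, and for the lower right corner in the lower frame. Reflection in the vertical axis replaces $(R,P,Q)$ by $(1/R,Q,P)$. So it suffices to treat these two corners.

Every nonzero inner entry lies on a path and thus has $g\le h_1$. By compactness, finitely many of the inequalities, each slightly relaxed, already confine a point of $\mathcal T$ to the $\varepsilon$-neighbourhood of $\mathcal K$. So Theorem 4.4 proves the first statement.

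For the second statement, it suffices by compactness to treat one point of the arctic curve at a time. Regard $h_1/n$ and $\mathfrak h$ as functions of $\sigma$. The former is convex, and the latter is real analytic. Since $G$ and $G+B$ are odd at infinity, Lemma 3.2 gives

$$
\zeta(\xi)=\frac1\xi+O(\xi),\qquad \zeta(\eta-\xi)=\frac{1+\lambda}\xi+O(\xi).
$$

As $\xi\to0$, the function $\mathfrak h$ therefore tends to $1+\lambda/2$ in the upper frame and to $\lambda/2$ in the lower frame. In particular, $\mathfrak h$ is positive.

A vertex of $\gamma_1$ that maximises $g$ provides the subgradient $-v/n$ of $h_1/n$. By Theorem 4.4 and convexity, its scaled position converges in probability to

$$
e(\xi)=\bigl(\mathfrak h-\sigma\,\partial_\sigma\mathfrak h,\ -\partial_\sigma\mathfrak h\bigr).
$$

If $e(\xi)$ is interior to $\mathcal T$, then $\gamma_1$ turns from horizontal to vertical at this vertex. Another path could touch it there only from the outer side, where there is none. So the entry is nonzero.

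At a point of the arctic curve, equality holds in one of the inequalities for some $0<\xi\le\xi_*$. If $\xi<\xi_*$, the derivative of the inequality vanishes too, so the point is $e(\xi)$ and we are done. If $\xi=\xi_*$, the point lies on the tangent ray that continues the arc beyond $e(\xi_*)$.

In the upper frame, we have $U'(\eta/2)=0$ and $\omega'(\eta/2)\ne0$. This places $e(\eta/2)$ on the left side, so the ray contains no interior point of $\mathcal T$. In the lower frame with $\xi_Q=\eta/2$, the ray lies on the line of the right side, because $L(\eta/2)=0$.

There remains the lower frame with $\xi_Q<\eta/2$. By Theorem 4.4 for $\mathbb P_0$, the function $\mathfrak h$ is convex on all of $\sigma>1$. It is analytic and decreases from $\lambda$ to $\lambda/2$, so it is strictly convex. Hence $e(\xi_Q)$ is not on the right side, and the ray reaches that side after a segment of positive length. We show that $\gamma_1$ follows this segment.

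Take $\xi=\xi_Q$. By continuity in $\sigma$, we still have $h_1/n\to\mathfrak h(\xi)$, and $\gamma_1$ visits a vertex $e_1$ whose scaled position tends to $e(\xi)$. Let $d=l-1-u+v$ measure the distance from the right side. Let $e_2$ be the first vertex after $e_1$ with $d=D$, where $D$ is a large constant.

Suppose that $g$ falls below $g(e_1)-\varepsilon n$ between $e_1$ and $e_2$. Put $\theta=\lfloor g(e_1)\rfloor$, and take the stretch below $\theta$ that contains the low point, cut off at $e_2$. It avoids the right side, so Lemma 4.1(a) applies with a rate $\delta$ that does not depend on $D$.

If the stretch returns to the level $\theta$, replace it by a piece in the strip $\theta\le g\le\theta+W$. This piece avoids the right side if $D$ is large compared with $W$.

Otherwise, follow the strip until $d=D$, which happens before the time of $e_2$. Then proceed to $e_2$ within the band $0\le d\le D$. By (4.1), excursions from the right side have total mass exactly $1$, and those of height at most $D$ have total mass tending to $1$ as $D\to\infty$. We go straight to the side, concatenate such excursions, and go straight back. By the renewal theorem, the total mass of these pieces is at least $e^{-\delta'n}$ if $D$ is large. If only a bounded time remains, a single zigzag suffices.

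In both cases, the new piece lies strictly on the outer side of the old one, where there are no paths. The replacement principle shows that the fall has exponentially small probability.

So $g/n\to\mathfrak h(\xi_Q)$ uniformly between $e_1$ and $e_2$. Thus $\gamma_1$ follows the whole segment, and all its runs there have length $o(n)$. It therefore turns from horizontal to vertical near every point of the segment. ∎

## 5 The $1$-, $2$- and $3$-Enumeration

The values $M=1,2,3$ correspond to $\eta=\pi/3,\pi/4,\pi/6$. For the $M$-enumeration we have $P=Q=1<M+\sqrt M$, so no straight segments occur.

*Proof of Corollary 1.4.* Let $\lambda>0$. The residues of $2\mathrm i\phi'$ are $\pm1$, so $e^{2\mathrm i\phi(w)}$ is meromorphic. It has period $2\pi\mathrm i$ and is multiplied by $e^{4\mathrm i\eta}$ under $w\mapsto w+2T$. If $\eta/\pi$ is rational, it is elliptic and shares a period lattice with $z(w)$. Hence $\zeta(\xi)$ is an algebraic function of $e^{2\mathrm i\xi}$, which is also clear for $\lambda=0$. The same then holds for $\omega$, $U$, $L$ and the points $e(\xi)$. So the arcs are algebraic.

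For $M=1$, we find the equation explicitly. Let $\lambda>0$ and consider

$$
(z+\mathrm i\lambda)^3e^{6\mathrm iG(z)}+(z-\mathrm i\lambda)^3e^{-6\mathrm iG(z)}.
$$

On the support of $\varrho$, the two boundary values of $G$ have sum $\pm\pi/3-B(z)$. So crossing the support exchanges the two summands, and their sum is an odd entire function. At infinity it equals $2(z^2+\lambda^2)^{3/2}\cos(3B+6G)$, where $3B+6G=3(\lambda+2)/z+O(z^{-3})$. It is therefore the polynomial $2z^3-6(\lambda^2+6\lambda+6)z$. Thus $\zeta=\zeta(\xi)$ satisfies the cubic equation

$$
\mathrm{Re}\bigl((\zeta+\mathrm i\lambda)^3e^{6\mathrm i\xi}\bigr)=\zeta^3-3(\lambda^2+6\lambda+6)\,\zeta .
$$

This holds for $\lambda=0$ too, where $\zeta=3/\sin3\xi$. In particular, $\zeta(\pi/6)^2=3(\lambda^2+3\lambda+3)$.

The leftmost $1$-column is the column in which $\gamma_1$ ends in the upper frame, and its index equals the index of the row of this endpoint. The path passes arbitrarily close to the point $e(\eta/2)$ on the left side. Only a small fraction of its steps remain there, so its endpoint converges to $e(\eta/2)$. The limit of the scaled index is therefore

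$$
\frac{U(\eta/2)}{2\,\omega(\eta/2)}=\frac{2\sqrt3\,(2+\lambda)-2\zeta(\pi/6)}{2\sqrt3}=2+\lambda-\sqrt{\lambda^2+3\lambda+3}.
$$

Finally, for $\lambda=0$ and $\eta=\pi/3$, the first inequality of Definition 1.2 simplifies to

$$
(1+|x|)\sin\xi+(2-y)\sin(\pi/3-\xi)\le\sqrt3 .
$$

The envelope of these lines is $(1+|x|)^2-(1+|x|)(2-y)+(2-y)^2=3$, that is, $x^2+|x|y+y^2=3y$. ∎

The last curve is the part of the arctic curve of $2n\times2n$ alternating sign matrices that lies above both diagonals.

Our argument does not cover the other values of $M$. For $M<1$, the monotonicity used in Section 4 fails. For $M\ge4$, Section 3 requires a different equilibrium problem. The limit shape inside $\mathcal K$ also remains to be found.
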